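# A study of the nef cone of the symmetric products of a curve

Claude

*Autonomous unpublished manuscript*

## Introduction

Among the varieties attached to a curve, the symmetric products have particularly simple numerical invariants, and yet their nef cones are known in few cases. Let $C$ be a smooth connected projective curve over $\mathbf C$, of genus $g\ge2$, and let $C_d$ be its $d$-th symmetric product, with $d\geq2$. We write $x$ for the class of the divisor $p+C_{d-1}$, and $\theta$ for the pull-back of a theta divisor of the Jacobian. The class $x$ is ample and $\theta$ is nef.

When $C$ is very general, these two classes span the Néron–Severi space [1, VIII.5]. One boundary ray of the nef cone is then spanned by $dg\,x-\theta$ [11]. The other is given by the number
$$\tau(C,d)=\sup\{t\in\mathbf R:\ \theta-tx\text{ is nef on }C_d\}.$$
We denote by $\tau(g,d)$ its value for a very general curve. Its determination is an open problem going back to Kouvidakis [8]; see also [10, §1.5]. We solve it here asymptotically whenever $d=o(g)$, and also when $d/g$ tends to the inverse of a square. We do not obtain the exact value of $\tau(g,d)$.

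### 0.1. Reminders on the known cases

As soon as $C$ has a pencil of degree $d$, we have $\tau(C,d)=0$. Pacienza [11] treated the last degree before the gonality in even genus, and found $\tau(2d,d)=2$ for $d\ge3$.

For $d=2$, Kouvidakis [8] proved $\tau(g,2)=g-\sqrt g$ when $g$ is a square. Ciliberto and Kouvidakis [5], then Ross [12], related the other genera to Nagata's conjecture; see also [2]. Adding up pull-backs from $C_2$ gives
$$g-\tau(g,d)\le(d-1)\bigl(g-\tau(g,2)\bigr).\tag{1}$$
The right side is about $(d-1)\sqrt g$, so this says nothing once $d>\sqrt g+1$. To our knowledge, the asymptotic size of $g-\tau(g,d)$ was not known for any fixed $d\ge3$.

### 0.2. Determination of $\tau(g,d)$ by the Hermite polynomials

Define $\mathrm{He}_0=1$, $\mathrm{He}_1=X$ and $\mathrm{He}_{k+1}=X\,\mathrm{He}_k-k\,\mathrm{He}_{k-1}$. Let $h_d$ be the largest zero of $\mathrm{He}_d$. Thus
$$h_2=1,\qquad h_3=\sqrt3,\qquad h_4=\sqrt{3+\sqrt6},$$
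and $h_d\sim2\sqrt d$ as $d\to\infty$ [13, §6.32].

**Theorem 1.** *Let $g\to\infty$, and let $d\ge2$ vary in any way such that $d/g\to0$. Then*
$$\tau(g,d)=g-(1+o(1))\,h_d\sqrt g.\tag{2}$$

*Remarks.*
1. The upper bound comes from the inequality $(\theta-tx)^d\ge0$. The theorem says that, asymptotically, no proper subvariety of $C_d$ imposes a stronger condition.
2. In particular, (1) is asymptotically sharp for no $d\ge3$.

For fixed $d$ we also obtain the pseudoeffective cone to the same precision.

**Corollary 2.** *Fix $d\ge2$. For $C$ very general of genus $g$, the largest $t$ such that $\theta-tx$ is pseudoeffective on $C_d$ is $g-(h_d+o(1))\sqrt g$.*

### 0.3. Explicit bounds

For large $d$, Theorem 1 follows from statements valid in every genus.

**Theorem 3.** *For all integers $g\ge2$, $d\ge2$ and $r\ge1$, we have*
$$\tau(g,d)\ge(r-1)\Bigl(\frac gr-d+1\Bigr).$$

**Theorem 4.** *For $2\le d\le g$, we have*
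$$-\frac38\,\frac{d^{3/2}}{g^{1/2}}\ \le\ \tau(g,d)-(\sqrt g-\sqrt d)^2\ \le\ 9\,\frac{g^{1/2}}{d^{1/6}}.\tag{3}$$
*If $g\to\infty$ and $d/g\to1/r^2$ with $r$ an integer, then $\tau(g,d)/g\to(1-1/r)^2$.*

### 0.4. Application to correspondences

The Castelnuovo–Severi inequality bounds the self-intersection of a correspondence of degrees $d$ and $e$ by $2de$. On a very general curve, the sign of this self-intersection can change only near $d=g/4$.

**Corollary 5.** *Let $C$ be very general and $B$ any smooth connected projective curve. Let $Z\neq0$ be an effective divisor on $B\times C$, finite of degree $d$ over $B$, and put $e=Z\cdot(B\times\{p\})$. Then*
$$Z^2\le e\,(4d-g-2).$$
*Conversely, if $g/4+9g^{1/3}\le d\le g$, there exist such $B$ and $Z$ with $Z^2>0$.*

### 0.5. Plan

Chapter 1 recalls the intersection theory of $C_d$ and gives the upper bounds. Chapter 2 treats fixed $d$, by means of a nodal curve whose nodes are gathered in clusters. Chapter 3 treats large $d$, by placing $C$ on a K3 surface, and completes the proofs.

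# Chapter 1. The self-intersection bound

## 1.1 Reminders on tautological classes

For a line bundle $L$ on $C$, let $L^{[d]}$ be the bundle on $C_d$ with fibre $H^0(L|_D)$ at $D$. Put $\delta=-c_1(\mathcal O^{[d]})$. By [1, VIII.2 and VIII.3], we have
$$\delta=(g+d-1)x-\theta,\qquad c_1(L^{[d]})=(\deg L)\,x-\delta,\qquad x^{d-i}\theta^i=\frac{g!}{(g-i)!},\tag{1.1}$$
the last formula holding for $0\le i\le d\le g$. On $C^d$, the classes $x$ and $\delta$ pull back to $\sum_iF_i$ and $\sum_{i<j}\Delta_{ij}$. Here $F_i$ is a fibre of the $i$-th projection and the $\Delta_{ij}$ are the diagonals.

**Lemma 6.** *The function $C\mapsto\tau(C,d)$ attains its maximum at every very general curve of genus $g$.*

*Proof.* Take a smooth family over an irreducible variety containing every curve of genus $g$. By (1.1), applied to $\mathcal O$ and $\omega$, the classes $x$ and $\theta$ come from $\mathbf Q$-line bundles on the relative symmetric product.

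Since $x$ is ample, $\theta-tx$ is ample exactly when $t<\tau(C,d)$. For rational $t$ this is an open condition on the base. The maximum is attained on the intersection of those open sets which are non-empty. $\square$

## 1.2 Laguerre polynomials

Suppose $d\le g$ and put $\alpha=g-d$. Formula (1.1) gives
$$P(t):=(\theta-tx)^d=d!\sum_{k=0}^d\binom g{d-k}\frac{(-t)^k}{k!}=d!\,L_d^{(\alpha)}(t).$$
By the three-term recurrence for Laguerre polynomials [13, §5.1], the zeros of $P$ are the eigenvalues of the symmetric tridiagonal matrix $J$, indexed by $0,\dots,d-1$, with entries
$$J_{k,k}=2k+\alpha+1,\qquad J_{k-1,k}=-\sqrt{k(k+\alpha)}.$$
Let $\lambda(g,d)$ be the smallest zero. Estimates of the following kind for $\lambda(g,d)$ are classical, and we include a proof.

**Proposition 7.** *We have $\tau(g,d)\le\lambda(g,d)$ and*
$$\lambda(g,d)\le(\sqrt g-\sqrt d)^2+9g^{1/2}d^{-1/6}.\tag{1.2}$$
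*For fixed $d$, we have $\lambda(g,d)=g-h_d\sqrt g+O(1)$.*

*Proof.* For $t<\tau(g,d)$ the class $\theta-tx$ is ample, so $P(t)>0$. This proves the first assertion.

For fixed $d$, we have $J=gI-\sqrt g\,J_0+O(1)$, where $J_0$ is tridiagonal with zero diagonal and off-diagonal entries $\sqrt k$. The characteristic polynomial of $J_0$ is $\mathrm{He}_d$, whence the last assertion.

For $d=2$, inequality (1.2) follows from $\lambda(g,2)=g-\sqrt g$. For $d\ge3$, put $M=\lceil2d^{1/3}\rceil\le d$. Let $u$ be the vector with $u_{d-j}=\sin(\pi j/M)$ for $1\le j<M$, and other coordinates zero. Then
$$\sum_k u_ku_{k-1}=\cos(\pi/M)\sum_k u_k^2.$$
The diagonal entries of $J$ are at most $g+d$. On the support of $u$, we have
$$|J_{k-1,k}|\ge\sqrt{(d-M)(g-M)}\ge\sqrt{gd}\,(1-M/d).$$
The Rayleigh quotient of $u$ therefore gives
$$\lambda(g,d)\le(\sqrt g-\sqrt d)^2+2\sqrt{gd}\,\Bigl(\frac Md+\frac{\pi^2}{2M^2}\Bigr).$$
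The last bracket is at most $(3+\pi^2/8)\,d^{-2/3}$, and (1.2) follows. $\square$

# Chapter 2. The case of fixed degree

Degeneration to a nodal curve was used for $d=2$ by Ciliberto and Kouvidakis [5]. Gathering points into clusters is familiar from work on Nagata's conjecture, such as Biran's [4]. The recursion in Section 2.2 is the one satisfied by the matching polynomials of complete graphs [6].

## 2.1 Multiplicities and specialization

Let $B$ be a smooth connected projective curve, and let $f,f'$ be morphisms from $B$ to smooth projective curves $Y,Y'$. For a finite set $\Sigma\subset Y\times Y'$, put
$$m_\Sigma(f,f')=\sum_{\sigma\in\Sigma}\operatorname{mult}_\sigma\bigl((f,f')_*B\bigr).$$
We allow constant maps. They have degree $0$, and the cycle $(f,f')_*B$ is zero when both maps are constant. Otherwise, its multiplicity at $(p,q)$ is
$$\sum_{b\in B}\min\bigl(\operatorname{ord}_bf^*p,\ \operatorname{ord}_bf'^*q\bigr),\tag{2.1}$$
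with the convention that the order is infinite for a map constantly equal to the point in question.

Let $\mathbf K$ be an algebraic closure of $\mathbf C((\varepsilon))$. As a field it is isomorphic to $\mathbf C$. We call a finite family of points of $\mathbf A^1\times\mathbf A^1$ *generic* if all their coordinates are algebraically independent over $\mathbf Q$. Two generic families of the same size, over $\mathbf C$ or over $\mathbf K$, correspond under an isomorphism of fields. To prove an inequality for all curves $B$, we may therefore choose the generic family over $\mathbf K$ as we please.

Suppose that $B$ is defined over $\mathbf K$, with finitely many morphisms to generic fibres of projective $\mathbf C[[\varepsilon]]$-schemes. After a finite base change, $B$ has a semistable model to which all these morphisms extend. We denote by $B_\beta$ the normalized components of its special fibre. We shall use two standard facts.

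- Push-forward commutes with specialization of cycles. In particular, the degree of a function on $B$ is the sum of the degrees of its reductions on the $B_\beta$.
- In a smooth family of surfaces, the multiplicity of an effective divisor along a section can only increase under specialization.

Fix an integer $N\ge1$ and put $\nu=\sqrt{N/2}$.

**Lemma 8.** *Let $\Sigma$ be a generic family of $N$ points and let $a>0$. For all $f,f':B\to\mathbf P^1$, we have*
$$m_\Sigma(f,f')\le(a\nu+1)\deg f+(\nu/a+1)\deg f'.$$

*Proof.* Put $u=\lceil a\nu\rceil$ and $v=\lceil\nu/a\rceil$. A general pencil in $|\mathcal O(u,v)|$ has $2uv\ge N$ distinct base points. Specialize $\Sigma$ to $N$ of them, and intersect the limit of $(f,f')_*B$ with a general member of the pencil. This gives $m_\Sigma(f,f')\le u\deg f+v\deg f'$. $\square$

## 2.2 An inequality for several functions

Fix $d\ge2$ and a real number $c>h_d$. The zeros of the Hermite polynomials interlace, so the numbers $a_k=\mathrm{He}_k(c)/\mathrm{He}_{k-1}(c)$ are positive for $1\le k\le d$. They satisfy
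$$a_1=c,\qquad a_{k+1}=c-k/a_k.\tag{2.2}$$

**Proposition 9.** *Let $1\le k\le d$. For $1\le i<j\le k$, let $\Sigma_{ij}$ be a set of $N$ points, these sets forming together a generic family. Let $f_1,\dots,f_k:B\to\mathbf P^1$ have degrees $e_1,\dots,e_k$. For every index $l$, we have*
$$\sum_{i<j}m_{\Sigma_{ij}}(f_i,f_j)\le(c\nu+k)\sum_ie_i-a_k\nu\,e_l.\tag{2.3}$$

*Proof.* The case $k=1$ is clear. Assume the result for some $k<d$. By symmetry, it suffices to treat $k+1$ functions with $l=k+1$.

We work over $\mathbf K$. For $i<j\le k$, take $\Sigma_{ij}$ with coordinates in $\mathbf C$. For $j\le k$, take
$$\Sigma_{j,k+1}=\{(p,\ j+\varepsilon q):(p,q)\in\Sigma_j\},$$
where the sets $\Sigma_{ij}$ and $\Sigma_j$ form a generic family over $\mathbf C$. The resulting family over $\mathbf K$ is generic.

Put $\varphi_j=(f_{k+1}-j)/\varepsilon$, and choose a model on which all the $f_i$ and $\varphi_j$ extend. We have
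$$m_{\Sigma_{j,k+1}}(f_j,f_{k+1})=m_{\Sigma_j}(f_j,\varphi_j).$$
The left side of (2.3) is thus at most $\sum_\beta m^\beta$, where
$$m^\beta=\sum_{i<j\le k}m_{\Sigma_{ij}}(f_i^\beta,f_j^\beta)+\sum_{j\le k}m_{\Sigma_j}(f_j^\beta,\varphi_j^\beta),$$
and the exponent $\beta$ denotes reduction on $B_\beta$.

If $\varphi_j^\beta$ is not identically $\infty$, then $f_{k+1}^\beta$ is the constant $j$. So the second sum has at most one non-zero term. Let $j$ be its index, or any index if there is none.

Apply the induction hypothesis to the first sum, with distinguished index $j$. Apply Lemma 8 to the second sum, with $a=a_k$. The two terms $\pm a_k\nu\deg f_j^\beta$ cancel, and we obtain
$$m^\beta\le(c\nu+k+1)\sum_{i\le k}\deg f_i^\beta+(\nu/a_k+1)\sum_{i\le k}\deg\varphi_i^\beta.$$
Each $\varphi_i$ has degree $e_{k+1}$. Summing over $\beta$ gives the bound
$$(c\nu+k+1)\sum_{i\le k}e_i+(k\nu/a_k+k)\,e_{k+1},$$
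and we conclude by (2.2). $\square$

## 2.3 Choice of the nodes

In Proposition 9, each pair of indices has its own set of points. On a nodal curve, all pairs see the same nodes. We reduce to the former situation by distributing the nodes among many clusters. Two functions may still fall in the same cluster, and the genus of the normalization will pay for these coincidences.

**Proposition 10.** *Let $c'>h_d$. For every sufficiently large $g$, there are a smooth curve $Y$ of genus $\gamma\le g$ and distinct points $p_s,q_s\in Y$, for $1\le s\le g-\gamma$, with the following property. Let $\Sigma$ consist of all the $(p_s,q_s)$ and $(q_s,p_s)$. For all $z_1,\dots,z_d:B\to Y$, of degrees $e_1,\dots,e_d$, we have*
$$\sum_{i<j}\bigl(\Delta_Y\cdot\Gamma_{ij}+m_\Sigma(z_i,z_j)\bigr)\le c'\sqrt g\,\sum_ie_i,\qquad\Gamma_{ij}=(z_i,z_j)_*B.\tag{2.4}$$

*Proof.* Choose $c>h_d$, then $M>0$ and $N$, such that
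$$c+d/M+3d/\nu<c'.$$
Put $R=d(M\nu+1)$. These numbers remain fixed as $g\to\infty$. Let $\ell$ be the least integer with $N\binom\ell2\ge g$, so that $\nu\ell\sim\sqrt g$.

Let $Y$ be a smooth plane curve of degree $n=\lceil\ell^{3/4}\rceil$. For large $g$, its genus satisfies
$$\gamma\le g,\qquad 2\gamma-2\ge2R\ell.\tag{2.5}$$
The ideal of the diagonal of $\mathbf P^2\times\mathbf P^2$ is generated in bidegree $(1,1)$. Hence $n(F_1+F_2)-\Delta_Y$ is nef on $Y\times Y$.

*Construction of the points.* Choose $\ell$ points of $Y(\mathbf C)$, and blow them up in the special fibre of $Y\times\operatorname{Spec}\mathbf C[[\varepsilon]]$. We obtain a model $\mathcal Y$, with an exceptional line $P_A$ above each chosen point $A$. If $u_A$ is a local parameter at $A$, then $u_A/\varepsilon$ is a coordinate on $P_A$.

For each unordered pair $\{A,A'\}$, choose $N$ points of $P_A\times P_{A'}$, the whole family being generic. Lift them to pairs of points of $Y(\mathbf K)$. We shall prove (2.4) over $\mathbf K\simeq\mathbf C$ with all these $N\binom\ell2$ pairs. Keeping only $g-\gamma$ of them can only decrease the left side.

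*Contribution of one component.* Choose a model of $B$ on which the $z_i$ extend to $\mathcal Y$. Then $\sum_{i<j}m_\Sigma(z_i,z_j)\le\sum_\beta m^\beta$, where $m^\beta$ is the corresponding sum for $B_\beta$ and the reduction of $\Sigma$.

Let $I_\beta$ be the set of indices $i$ such that $z_i$ maps $B_\beta$ onto one of the lines $P_A$, and let $e_i^\beta$ be the degree of this map. Choose $I'_\beta\subset I_\beta$ containing exactly one index for each line that occurs. Put
$$E_\beta=\sum_{i\in I_\beta}e_i^\beta,\qquad E''_\beta=\sum_{i\in I_\beta\setminus I'_\beta}e_i^\beta.$$
Three kinds of pairs $\{i,j\}$ contribute to $m^\beta$.

1. One of the two maps is constant. The chosen coordinates are all distinct, so these pairs contribute at most $dE_\beta$.
2. Both indices lie in $I'_\beta$. By Proposition 9, these pairs contribute at most $(c\nu+d)E_\beta$.
3. Both indices lie in $I_\beta$, and one of them, say $i$, is not in $I'_\beta$. If the two lines coincide, the contribution is zero. Otherwise Lemma 8 bounds it by $(M\nu+1)e_i^\beta+(\nu/M+1)e_j^\beta$.

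It follows that $m^\beta\le(c\nu+d\nu/M+3d)E_\beta+RE''_\beta$.

For given $i$ and $A$, the degrees of the maps $z_i:B_\beta\to P_A$ add up to $e_i$. Hence $\sum_\beta E_\beta=\ell\sum_ie_i$, and
$$\sum_{i<j}m_\Sigma(z_i,z_j)\le\ell\,(c\nu+d\nu/M+3d)\sum_ie_i+R\sum_\beta E''_\beta.\tag{2.6}$$

*The coincidences.* Let $\overline\Gamma_{ij}$ be the limit of $\Gamma_{ij}$ in $Y\times Y$. Fix $A$ and $i\ne j$. We claim that
$$\sum_\beta e_i^\beta\le\operatorname{mult}_{(A,A)}\overline\Gamma_{ij},\tag{2.7}$$
where the sum is over the components mapped onto $P_A$ by both $z_i$ and $z_j$.

For general $\kappa\in\mathbf C$, the right side is the intersection number at $(A,A)$ of $\overline\Gamma_{ij}$ with the curve $u_A(z)=\kappa u_A(z')$. Let $\kappa'\in\mathbf C$ be general as well. By conservation of number, this intersection number counts, with multiplicities, the zeros $b\in B(\mathbf K)$ of
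$$\psi=\frac{u_A(z_i)-\kappa u_A(z_j)}\varepsilon-\kappa'$$
such that $(z_i(b),z_j(b))$ reduces to $(A,A)$.

On each component occurring in (2.7), the reduction of $\psi$ has degree at least $e_i^\beta$, because $\kappa$ is general. Its zeros are simple, and they avoid the nodes of the special fibre and the poles of the two coordinates, because $\kappa'$ is general. By Hensel's lemma they lift to distinct zeros of $\psi$ of the required kind. This proves (2.7).

Put $\mu_{ij}=\sum_A\operatorname{mult}_{(A,A)}\overline\Gamma_{ij}$. Every index of $I_\beta\setminus I'_\beta$ shares its line with another index, so (2.7) gives
$$\sum_\beta E''_\beta\le2\sum_{i<j}\mu_{ij}.\tag{2.8}$$
Write $\overline\Gamma_{ij}=k\Delta_Y+\Gamma'$, with $\Gamma'$ effective and not containing $\Delta_Y$. We have
$$\Gamma'\cdot\Delta_Y\le n(e_i+e_j),\qquad\mu_{ij}\le k\ell+\Gamma'\cdot\Delta_Y,$$
and $\Delta_Y\cdot\Gamma_{ij}=\Gamma'\cdot\Delta_Y-k(2\gamma-2)$. By (2.5), we obtain
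$$\Delta_Y\cdot\Gamma_{ij}+2R\mu_{ij}\le(1+2R)\,n\,(e_i+e_j).\tag{2.9}$$

By (2.6), (2.8) and (2.9), the left side of (2.4) is at most
$$\Bigl(\nu\ell\,\bigl(c+d/M+3d/\nu\bigr)+(1+2R)\,nd\Bigr)\sum_ie_i.$$
Since $\nu\ell\sim\sqrt g$ and $n=o(\sqrt g)$, the proposition follows. $\square$

## 2.4 Smoothing

**Proposition 11.** *For fixed $d$, we have $\tau(g,d)=g-(h_d+o(1))\sqrt g$.*

*Proof.* Proposition 7 gives the upper bound. For the lower bound, let $c'>h_d$ and take $Y$ as in Proposition 10. Gluing each $p_s$ to $q_s$ gives an irreducible nodal curve $C_0$ of arithmetic genus $g$. Let $\mathcal C\to T$ be a smoothing of $C_0$ over a smooth curve.

Let $\mathcal W$ be the blow-up of the $d$-fold fibre product of $\mathcal C$ over $T$ along the product of the ideals of the diagonals. The inverse image of each diagonal is a Cartier divisor $\Delta_{ij}$ on $\mathcal W$. Let $F_i$ be the pull-back of $\omega_{\mathcal C/T}/(2g-2)$ by the $i$-th projection. Above a smooth fibre $C$, we recover $C^d$ and the classes of Section 1.1. We show that
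$$\mathcal L=c'\sqrt g\,\sum_iF_i-\sum_{i<j}\Delta_{ij}$$
is nef on the special fibre $\mathcal W_0$.

Let $B\to\mathcal W_0$ be a morphism from a smooth connected projective curve. Let $x_i:B\to C_0$ be its components, and choose lifts $z_i:B\to Y$. Then $F_i\cdot B=\deg z_i$. By (2.4), it suffices to prove
$$\Delta_{ij}\cdot B\le\Delta_Y\cdot\Gamma_{ij}+m_\Sigma(z_i,z_j).\tag{2.10}$$
The line bundle $\mathcal O(-\Delta_{ij})|_B$ is a quotient of the pull-back, as a module, of the ideal of the diagonal. We distinguish three cases.

*The maps $x_i$ and $x_j$ are different.* Then $\Delta_{ij}\cdot B$ is the length of the subscheme $\{x_i=x_j\}$. The points where $z_i=z_j$ contribute $\Delta_Y\cdot\Gamma_{ij}$. At a point sent to the two branches of a node, the length is the minimum appearing in (2.1). So (2.10) is an equality.

*The maps are equal and constant.* Then $\mathcal O(-\Delta_{ij})|_B$ is globally generated. Hence $\Delta_{ij}\cdot B\le0$, and the right side of (2.10) is zero.

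*The maps are equal and non-constant.* Then $z_i=z_j$, and $\mathcal O(-\Delta_{ij})|_B$ is the torsion-free quotient of $x_i^*\Omega^1_{C_0}$. Since $Y\to C_0$ is unramified, this quotient is $z_i^*\Omega_Y^1$. Hence $\Delta_{ij}\cdot B=(2-2\gamma)\deg z_i=\Delta_Y\cdot\Gamma_{ij}$.

Thus $\mathcal L$ is nef on $\mathcal W_0$, and therefore on a very general fibre [10, Prop. 1.4.14]. By (1.1) and Lemma 6, we obtain $\tau(g,d)\ge g+d-1-c'\sqrt g$ for all large $g$. $\square$

*Proof of Corollary 2.* Let $\sigma$ be the number in question. Clearly $\sigma\ge\tau(g,d)$. For $t<\tau(g,d)$, the class $\theta-tx$ is ample, so
$$0\le(\theta-\sigma x)(\theta-tx)^{d-1}=P(t)+\frac{\sigma-t}d\,P'(t).$$
All zeros of $P$ are real and greater than $t$. Hence $-P'(t)/P(t)\ge1/(\lambda(g,d)-t)$, and
$$\sigma\le t+d\,(\lambda(g,d)-t).$$
Let $t$ tend to $\tau(g,d)$, and apply Propositions 7 and 11. $\square$

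# Chapter 3. The case of large degree

Specialization to a curve on a K3 surface goes back to Lazarsfeld [9]. Pacienza [11] used it for the present problem, through the work of Voisin [14]. We combine it with the description of the nef cone of the Hilbert scheme.

## 3.1 The nef cone of the Hilbert scheme, after Bayer and Macrì

For every $g\ge2$, there is a K3 surface $S$ with $\operatorname{Pic}S=\mathbf ZH$ and $H^2=2g-2$, such that $|H|$ contains a smooth curve $C$ of genus $g$ [7].

The Néron–Severi space of the Hilbert scheme $S^{[d]}$ has a basis $\widetilde H,\widetilde\delta$, characterized by $c_1\bigl(\mathcal O(kH)^{[d]}\bigr)=k\widetilde H-\widetilde\delta$. Tautological bundles restrict to tautological bundles on $C_d\subset S^{[d]}$. By (1.1), the class
$$D_m=\frac m{2g-2}\widetilde H-\widetilde\delta$$
therefore satisfies
$$D_m|_{C_d}=\theta-(g+d-1-m)\,x.\tag{3.1}$$
The class $D_m$ is ample for large $m$.

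Put $n=d-1$ and $\mathbf v=(1,0,-n)$. The Mukai pairing is
$$\bigl((a,kH,s),(a',k'H,s')\bigr)=(2g-2)kk'-as'-a's.$$
The Mukai isomorphism identifies the Néron–Severi space with $\mathbf v^\perp\otimes\mathbf R$, and sends $D_m$ to $\bigl(1,-\frac m{2g-2}H,n\bigr)$ [3, §13].

**Theorem 12** (Bayer–Macrì [3, Thm 12.1]). *Cut the closed positive cone of $\mathbf v^\perp\otimes\mathbf R$ by the walls $\mathbf a^\perp$, where $\mathbf a$ runs over the non-zero integral algebraic Mukai vectors with*
$$\mathbf a^2\ge-2,\qquad 0\le(\mathbf v,\mathbf a)\le\mathbf v^2/2.$$
*The nef cone of $S^{[d]}$ is one of the resulting chambers.*

For $\mathbf a=(a,kH,s)$, these conditions imply
$$as\le(g-1)k^2+1,\qquad|an-s|\le n.\tag{3.2}$$
The class $D_m$ lies on the wall $\mathbf a^\perp$ exactly when $km+an+s=0$.

## 3.2 Position of the walls

**Lemma 13.** *Let $a,k,s$ be integers satisfying (3.2), with $k\neq0$. For every integer $r\ge1$, we have*
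$$\frac{|an+s|}{|k|}\le rn+\frac gr.$$

*Proof.* We may assume $k>0$ and $an+s\ge0$. Put $u=a/k$ and $w=s/k$. Then $uw\le g$ and $|un-w|\le n/k$.

If $u>r$, then $u\ge r+1/k$, whence $w\ge rn$. If $u<r$, then $u\le r-1/k$, whence $w\le rn$. In all cases $(u-r)(rn-w)\le0$, so
$$un+w=rn+\frac{uw}r+\frac{(u-r)(rn-w)}r\le rn+\frac gr.\qquad\square$$

*Proof of Theorem 3.* Let $m>m_0=rn+g/r$. Then $m^2>4n(g-1)$, so $D_m$ lies in the interior of the positive cone.

By Lemma 13, it lies on no wall with $k\ne0$. A wall with $k=0$ would require $s=-an$, and (3.2) would then force $\mathbf a=0$. By Theorem 12, the class $D_m$ is nef for all $m\ge m_0$. Lemma 6 and (3.1) now give
$$\tau(g,d)\ge g+n-m_0=(r-1)(g/r-n).\qquad\square$$

*Proof of Theorem 4.* The upper bound is Proposition 7. Put $\rho=\sqrt{g/d}\ge1$. For every integer $r\geq1$, Theorem 3 gives
$$\tau(g,d)\ge(r-1)\Bigl(\frac gr-d\Bigr)=(\sqrt g-\sqrt d)^2-\frac dr\,(r-\rho)^2.$$
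Take for $r$ an integer nearest to $\rho$. Then $|r-\rho|\le1/2$ and $r\ge2\rho/3$, which proves (3). If $\rho$ tends to an integer, both error terms are $o(g)$, which proves the last assertion. $\square$

*Proof of Theorem 1.* After passing to a subsequence, either $d$ is constant or $d\to\infty$. The first case is Proposition 11. In the second, (3) and $d=o(g)$ give
$$g-\tau(g,d)\sim2\sqrt{gd}\sim h_d\sqrt g.\qquad\square$$

## 3.3 Correspondences

*Proof of Corollary 5.* The divisor $Z$ defines a morphism $B\to C_d$ with $x\cdot B=e$. Let $\pi:Z\to B$ be the projection. By adjunction,
$$-\delta\cdot B=\deg\pi_*\mathcal O_Z=\chi(\mathcal O_Z)-d\,\chi(\mathcal O_B)=-\frac{Z^2}2-(g-1)e.$$
Comparing with (1.1), we find
$$Z^2=2\,(d\,x-\theta)\cdot B.\tag{3.3}$$
For $d\ge2$, Theorem 3 with $r=2$ gives $\theta\cdot B\ge(g/2-d+1)e$. This also holds for $d=1$, where $\theta\cdot B=ge$. The first assertion follows.

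Now let $d=g/4+u\le g$, with $u\ge9g^{1/3}$. Then
$$2\sqrt{gd}-g=\frac{4u}{1+\sqrt{1+4u/g}}\ge12g^{1/3}>9g^{1/2}d^{-1/6}.$$
By (3), we have $\tau(g,d)<d$. So $\theta-d\,x$ is negative on some irreducible curve in $C_d$. Take for $B$ its normalization and for $Z$ the pull-back of the universal divisor. Then $Z^2>0$ by (3.3). $\square$

## 3.4 Questions and perspectives

Theorem 1 suggests that $\tau(g,d)=\lambda(g,d)$ when $g$ is large compared with $d$. For $d=2$, this is the equality predicted in [8]. Our arguments do not give it.

Does $\tau(g,d)/g$ tend to $(1-\sqrt\eta)^2$ when $d/g\to\eta$, for every $\eta\le1/4$? Theorem 4 proves this for $\eta=1/r^2$. Some restriction on $\eta$ is necessary. The divisors subordinate to a pencil of minimal degree give the upper bound $1-2\eta$ for $\eta\le1/2$ [1, VIII.3], and this is smaller as soon as $\eta>4/9$.
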